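\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\kk}{\mathsf k}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[The Mumford--Shah flow and the healing of cracks]{Minimizing movements of the Mumford--Shah functional and the healing of cracks in the plane}
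\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the motion of the discontinuity set in the $L^2$ gradient flow of the planar Mumford--Shah functional, in the regime where cracks close. The flow is defined by De Giorgi's scheme, with global minimization and no constraint on the jump set. The limit problem is the heat equation outside a system of smooth arcs whose tips recede according to Griffith's criterion. We construct classical solutions of this problem and prove that the scheme converges to them, with rate $h^{1/4}$, for as long as the tips recede and the jump does not degenerate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the motion of the discontinuity set in the gradient flow of the Mumford--Shah functional
\[
E(v)=\int_{\T}|\nabla v|^2\,dx+\Ha(J_v),\qquad v\in SBV(\T),\quad \T=\R^2/\mathbb Z^2 .
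\]

The functional was introduced in image segmentation \cite{MS}, where the jump set $J_v$ is the set of edges. In brittle fracture \cite{FrM}, $v$ is an antiplane displacement and $J_v$ is the crack. Since $E$ is neither smooth nor convex, its gradient flow is defined through the minimizing movements of De Giorgi \cite{DG,Am}. Given $u_0$ and a time step $h>0$, one chooses recursively
\begin{equation}\label{scheme}
u_k\in\operatorname{argmin}\Big\{E(v)+\frac1h\int_{\T}(v-u_{k-1})^2\,dx:\ v\in SBV(\T)\Big\}
\end{equation}
and lets $h\to0$. Limits exist by compactness, and the problem is to identify them.

In dimension one, with a slightly different definition of the flow, Gobbino \cite{Go} obtained the heat equation with Neumann conditions at fixed jump points. In higher dimension, Morini \cite{Mo} proved by calibration that a smooth closed hypersurface carrying a nonvanishing jump stays at rest for a short time, while the function solves the heat equation on both sides. Ambrosio and Braides \cite{AB}, Chambolle and Doveri \cite{CD}, and Babadjian and Millot \cite{BM} studied variants in which the crack cannot decrease. They obtained forms of the heat equation and energy inequalities, but no law for the crack. To our knowledge, in dimension at least two the limit of \eqref{scheme} has been identified only when the discontinuity set does not move.

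A crack with endpoints behaves differently from a closed one. Moving a jump sideways by $\ell$ costs about $\ell/h$ in \eqref{scheme}, whereas moving a tip along the crack costs only $\ell^2/h$. One thus expects the crack to stay on its initial support and the tips to be in equilibrium at all times:
\begin{equation}\label{system}
\left\{
\begin{aligned}
&\pa_tu=\Delta u&&\text{in }\T\setminus K_t,\\
&\pa_\nu u=0&&\text{on both sides of }K_t,\\
&\lim_{r\to0}\frac1r\int_{B_r(x)}|\nabla u|^2=1&&\text{at every endpoint $x$ of }K_t.
\end{aligned}\right.
\end{equation}
The last line is Griffith's criterion, and it determines the velocity of the tips implicitly. For a straight crack and an odd function, \eqref{system} is the boundary combustion problem of \cite{CMS,PSS}.

Let $K_0$ be a finite disjoint union of smooth compact embedded arcs and closed curves, with $N>0$ endpoints. We call \emph{healing solution} a classical solution of \eqref{system} in which every tip recedes along $K_0$ with positive speed and the jump of $u$ vanishes only at the tips; see Definition \ref{defheal}. Our main result is the consistency of \eqref{scheme} with these solutions.

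\begin{theorem}\label{main}
Let $(u,K_t)$ be a healing solution on $[0,T]$. There exist $C,h_0>0$ with the following property. For $h\le h_0$, for every sequence of minimizers of \eqref{scheme} starting from $u(0)$, and for $kh\le T$, the set $\overline{J_{u_k}}$ is a system of $C^1$ curves diffeomorphic to $K_0$, and
\[
\|u_k-u(kh)\|_{L^2}+\dist_{\mathcal H}\big(\overline{J_{u_k}},K_{kh}\big)+|E(u_k)-E(u(kh))|\le Ch^{1/4}.
\]
In particular, $u$ is the only minimizing movement of $E$ on $[0,T]$ with initial datum $u(0)$.
\end{theorem}

Here $\dist_{\mathcal H}$ is the Hausdorff distance. No symmetry, no smallness and no convergence of energies is assumed. Healing solutions exist for every shape of the initial crack.

\begin{theorem}\label{exist}
Let $K_0$ be as above and let $c_1,\dots,c_N<0$. Consider the nonempty class of $u_0\in H^1(\T\setminus K_0)$ which have $\Delta u_0\in L^2$, satisfy the last two conditions in \eqref{system}, and have nonzero jump away from the tips. Those $u_0$ which generate, for a positive time, a healing solution with initial outward tip velocities $c_i$ are dense in this class for the norm $\|u_0\|_{H^1}+\|\Delta u_0\|_{L^2}$.
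\end{theorem}

We do not treat advancing tips, whose path is a further unknown, nor the opening of holes where the jump vanishes, nor data that violate Griffith's criterion.

Let us describe the proof of Theorem \ref{main}. As in the consistency results for flows of sets \cite{ATW,JN,CFJK,Ku}, we use almost minimality and $\eps$-regularity to write each new interface as a graph, and we propagate this information through an estimate on the discrete velocity. Here the minimizers are uniformly almost minimal only below the scale $\sqrt h$ near a tip, and below the scale $h$ far from it. For this reason the recent solution of the Mumford--Shah conjecture \cite{De,OA} does not by itself control the scheme, and we do not use it. Moreover, the discrete crack may bend near its tips, and nothing prevents a discrete tip from advancing during some steps. We must show that the energy of these bends stays small compared with $\sqrt h$ over $T/h$ steps. There are three ingredients.
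\begin{itemize}
\item If $u_{k-1}$ is close to the solution at scale $\sqrt h$, then the new crack is again a graph, and its slope obeys a maximum principle away from the tips (Theorem \ref{onestep}). This relies on the minimality of the cracktip \cite{BD}.
\item The energy release rate, measured from outside the bent region, is at least one up to a small error (Lemma \ref{griffith}). This follows from Bonnet's monotonicity formula \cite{Bo}. The inequality is one-sided, and it has the favorable sign exactly when the tips recede.
\item A relative energy, in the spirit of \cite{FHLS}, controls the bending. We weight it with the exponential factor used for travelling fronts \cite{FM}, which cancels the singularity of $\pa_tu$ at the moving tips.
\end{itemize}
These bound the relative energy by $C\sqrt h$. A compactness argument then shows that only a small part of it can concentrate at scale $\sqrt h$, which closes the induction on all of $[0,T]$.

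Sections \ref{secnot} and \ref{secset} contain the notation and the setting. Section \ref{secpre} treats one step of the scheme, and Section \ref{seciter} the iteration. Theorems \ref{main} and \ref{exist} are proved in Sections \ref{secmain} and \ref{secex}.

\section{Notation and useful formulas}\label{secnot}

We write $\|\cdot\|$ for the $L^2$ norm, $B_r$ for discs and $Q_r=(-r,r)^2$. The symbol $\nabla v$ always denotes the approximate gradient. We set $\mu_v=|\nabla v|^2dx+\Ha|_{J_v}$ and $E(v;A)=\mu_v(A)$. For a closed set $\Sigma$, the statement ``$\Delta v=f$ off $\Sigma$'' includes the Neumann condition: $\int\nabla v\cdot\nabla\zeta=-\int f\zeta$ for all test functions $\zeta$ of class $H^1$ in the complement of $\Sigma$. The cracktip function is
\[
U=\sqrt{2r/\pi}\,\sin(\theta/2),\qquad|\theta|<\pi .
\]

\subsection{Minimizers}
For $g\in L^\infty_{\rm loc}$ let $\cF(v;A)=E(v;A)+\int_A(v-g)^2$. A \emph{minimizer with datum $g$} is a $GSBV$ function with locally finite $\cF$ which minimizes $\cF$ under compactly supported perturbations. For any $\tilde v$ it satisfies
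\begin{equation}\label{upper}
\cF(v;B_r)\le2\pi r+\cF(\tilde v;B_r).
\end{equation}
By \emph{truncation} we mean the following fact: if $g$ on a disc or square, and $v$ on its boundary, take values in an interval, then so does $v$ inside.

We call $v$ a $\Lambda$-minimizer if $E(v;B_r(x))\le E(\tilde v;B_r(x))+\Lambda r^2$ for all perturbations $\tilde v$ in $B_r(x)$. A minimizer with $|v|,|g|\le M$ is a $4\pi M^2$-minimizer. We use the following known results.
\begin{itemize}
\item[(R1)] The jump set of a $\Lambda$-minimizer is essentially closed, and $\Ha(J_v\cap B_r(x))\ge c(\Lambda)r$ for $x\in\overline{J_v}$ and $r\le1$; see \cite{DCL} and \cite[Theorem 7.21]{AFP}.
\item[(R2)] Let $v_j$ be $\Lambda$-minimizers in an open set. Suppose that $\Ha|_{J_{v_j}}$ converges weakly to the length measure on a line, and that $\nabla v_j$ converges in $L^2$ to a bounded field. Then locally, for large $j$, $\overline{J_{v_j}}$ is a graph, bounded in $C^{1,1/4}$ and converging to the line in $C^1$; see \cite[Theorem 8.2]{AFP}.
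\item[(R3)] Let $v_j$ be uniformly bounded minimizers in $B_4$ with uniformly bounded data, and let $\overline{J_{v_j}}$ converge to a radius in the Hausdorff distance. Then, for large $j$, $\overline{J_{v_j}}\cap B_2$ is a single $C^1$ arc with an endpoint $x_j\to0$, and $r^{-1}\int_{B_r(x_j)}|\nabla v_j|^2\to1$ as $r\to0$. The angle between the arc and the radial direction from $x_j$ tends to zero uniformly as $j\to\infty$. See \cite[Theorem 1.3.3 and Chapter 4]{DF}, which builds on \cite{Bo,BD,Da,AM,DFG}.
\item[(R4)] $U$ minimizes $E$ under compactly supported perturbations \cite{BD}; see also \cite{DDF}.
\end{itemize}
The last assertion in (R3) holds because the arc is close to a radius at every scale around $x_j$. Otherwise a blow-up at the largest bad scale would be a global minimizer whose crack is a single arc, hence a cracktip by \cite{Bo}.

\subsection{Slit circles}
Suppose that the crack meets $\pa B_r$ at one point. Rotate this point to $(-r,0)$ and measure the angle $\vartheta\in(0,2\pi)$ from it. On the circle write
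\[
v=\sum_{m\ge0}v_m\cos\frac{m\vartheta}2,\qquad r\pa_rv=\sum_{m\ge0}\tilde v_m\cos\frac{m\vartheta}2,\qquad
\alpha_m=\frac{\tilde v_m}2+\frac{mv_m}4,\quad\beta_m=\frac{\tilde v_m}2-\frac{mv_m}4 .
\]
The flux of $\nabla v$ through the circle is $4\pi\alpha_0$, and
\begin{equation}\label{fourier}
\begin{aligned}
\int_{\pa B_r}|\nabla v|^2&=\frac{2\pi}r\Big(4\alpha_0^2+\sum_{m\ge1}(\alpha_m^2+\beta_m^2)\Big),\\
I(r):=\frac1r\int_{\pa B_r}(v-v_0)\pa_rv&=\frac{2\pi}r\sum_{m\ge1}\frac{\alpha_m^2-\beta_m^2}m,\\
J(r):=\int_{\pa B_r}\big(|\nabla v|^2\nu_1-2\pa_1v\,\pa_rv\big)&=\frac{2\pi}r\Big(\alpha_1^2+4\alpha_0\alpha_2+2\sum_{m\ge1}\beta_m\alpha_{m+2}\Big).
\end{aligned}
\end{equation}
For the last line, note that $rJ=\operatorname{Re}\int_0^{2\pi}H^2e^{-i\vartheta}d\vartheta$, where $H=r\pa_rv-i\pa_\vartheta v=\sum(\alpha_me^{im\vartheta/2}+\beta_me^{-im\vartheta/2})$.

Now let $\Delta v=f$ off an arc which starts at the origin and makes a small angle with the radial direction. Set $d(r)=r^{-1}\int_{B_r}|\nabla v|^2$. Integration by parts and the Poincar\'e inequality give $d=I+O(\sqrt{rd}\,\|f\|_{L^2(B_r)})$. Since $rd'=\int_{\pa B_r}|\nabla v|^2-d$, we recover Bonnet's formula
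\begin{equation}\label{bonnet}
(\sqrt d\,)'\ge-Cr^{-1/2}\|f\|_{L^2(B_r)} .
\end{equation}

\section{Setting of the problem}\label{secset}

\subsection{Reduction to a fixed crack}
Extend $K_0$ to a smooth closed one-dimensional submanifold $\Gamma$. For each tip fix a subarc $\Gamma_i\subset K_0$ ending at it, with the $\Gamma_i$ compact and disjoint. Near $\Gamma_i$ we use coordinates $(s,y)$, where $y$ is a signed distance from $\Gamma$ and $s$ is the arclength of the projection, with $K_0=\{s\le0,\ y=0\}$. In these coordinates the metric is Euclidean up to $O(|y|)$. Discs around a tip are taken in these coordinates unless we say otherwise.

Let $\chi_i$ be cutoff functions with disjoint supports, even in $y$ and equal to one near $\Gamma_i$. Set $X_i=\chi_i\pa_s$ and $D_i=X_i\cdot\nabla$. For $p\in\R^N$ let $\Phi_p$ be the time-one map of $p\cdot X=\sum p_iX_i$, and let $K(p)=\Phi_p(K_0)\subset\Gamma$. We only consider $p$ for which $\Phi_p$ is the translation $s\mapsto s+p_i$ near the $i$-th tip. Define
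\[
V=H^1(\T\setminus K_0),\qquad\cD=\{w\in V:\Delta w\in L^2\text{ off }K_0\},\qquad A_pw=\big(\Delta(w\circ\Phi_{-p})\big)\circ\Phi_p .
\]
By \cite[Chapters 4 and 5]{Gr} (see also \cite{LT}), every $w\in\cD$ can be written as
\[
w=\sum_i\kk_i(w)U_i+w_{\rm reg},\qquad w_{\rm reg}\in H^2(\T\setminus K_0),
\]
where $U_i$ is $U(s,y)$ times a radial cutoff at the $i$-th tip. If $\Delta w\in L^3$, then $w_{\rm reg}\in W^{2,3}$ and so $\nabla w_{\rm reg}$ is bounded. The corresponding estimates hold. In particular, if $[w]$ denotes the jump,
\begin{equation}\label{Dbounds}
\int_{B_r(x)}|\nabla w|^2\le Cr\|w\|_{\cD}^2,\qquad|[w]|\le C\|w\|_{\cD}\dist(\cdot,\text{tips})^{1/2}.
\end{equation}
Also, $Y\cdot\nabla$ maps $\cD$ into $V$ whenever $Y$ is a smooth field vanishing at the tips. Since $\Phi_p$ preserves the normal direction along $\Gamma$, the Neumann Laplacian off $K(p)$ corresponds to $A_p$ on the fixed domain $\cD$, and $A_p:\cD\to L^2$ is smooth in $p$.

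For a smooth field $Y$ tangent to $\Gamma$ set
\[
\cT(v;Y)=\int|\nabla v|^2\dv Y-2\nabla v\cdot\nabla Y\,\nabla v-2\Delta v\;Y\cdot\nabla v .
\]
The integrand is the divergence of $|\nabla v|^2Y-2(Y\cdot\nabla v)\nabla v$, and $J\equiv1$ for $U$. Hence, for $w\in\cD$ and smooth $\omega$,
\begin{equation}\label{rellich}
\cT(w\circ\Phi_{-p};\omega X_i)=-\omega(x_i)\,\kk_i(w)^2,\qquad x_i\text{ the $i$-th tip of }K(p).
\end{equation}

\begin{lemma}\label{interp}
Let $w$ range in a bounded subset of $\cD$ on which $\kk_i\ge1/2$ for all $i$. For every $\kappa>0$ there is $C_\kappa$ such that
\[
|a|\le\kappa\|z\|_V+C_\kappa\|z-a\cdot Dw\|\qquad\text{for all }z\in V,\ a\in\R^N.
\]
\end{lemma}
\begin{proof}
Otherwise weak compactness gives $w\in\cD$ with $\kk_i(w)\ge1/2$ and $|a|=1$ such that $a\cdot Dw\in V$. This is impossible, because $\pa_sU\notin H^1$ near the tip.
\end{proof}

\subsection{Healing solutions}
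Griffith's criterion reads $\kk_i^2=1$. We orient $y$ near each tip so that it becomes $\kk_i=1$.

\begin{definition}\label{defheal}
A healing solution on $[0,T]$ is a pair $u(t)=w(t)\circ\Phi_{-p(t)}$, $K_t=K(p(t))$, for some choice of $\Gamma_i$ and $\chi_i$, such that the $i$-th tip stays in $\Gamma_i$, $p\in C^2([0,T];\R^N)$, $p(0)=0$, $w\in C^1([0,T];\cD)\cap C^2([0,T];V)$, and
\begin{equation}\label{fixed}
\dot w=A_pw+\dot p\cdot Dw,\qquad\kk_i(w)=1 .
\end{equation}
We also require, on $[0,T]$, that $\dot p_i<0$ and that $[w]\ne0$ away from the tips.
\end{definition}

Until Section \ref{secex} we fix such a solution, and constants may depend on it. By \eqref{fixed} we have $A_pw\in L^3$. Therefore
\begin{equation}\label{nondeg}
|\nabla w_{\rm reg}|\le C,\qquad|[w]|\ge c\dist(\cdot,\text{tips})^{1/2}.
\end{equation}

\subsection{The discrete flow}
Let $u_k$ solve \eqref{scheme} with $u_0=u(0)$, and put
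\[
\eps=\sqrt h,\qquad t_k=kh,\qquad\Sigma_k=\overline{J_{u_k}},\qquad f_k=\frac{u_k-u_{k-1}}h,\qquad f_0=\Delta u_0 .
\]
Then $\|u_k\|_\infty\le\|u_0\|_\infty$ and $\Delta u_k=f_k$ off $\Sigma_k$. The rescaled function $\eps^{-1/2}u_k(x+\eps\,\cdot)$ is a minimizer whose datum is the rescaled $u_{k-1}$.

The next definition involves constants $C_0,\delta,L,\eta$, which will be fixed in this order. The generic constants $C,c$ do not depend on $\eta$ or $h$.

\begin{definition}\label{defreg}
The index $k$ is \emph{regular} if all smaller indices are regular and the following hold.
\begin{itemize}
\item[(i)] $\Sigma_k$ is the normal graph over some $K(q_k)$ of a $C^1$ function $\phi_k$ with $|\phi_k'|\le\delta$. Moreover $d(0+)=1$ at each tip, and $|q_k-q_{k-1}|\le\eps$ if $k\ge1$.
\item[(ii)] $|\phi_k|\le b_k$, where $b_k=\frac1{8\eps}\big(s-m_{k,i}+(L+1)\eps\big)_+^2$ near the $i$-th tip, $m_{k,i}=\min_{j\le k}q_{j,i}$, and $b_k=0$ elsewhere.
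\item[(iii)] $u_k$ oscillates by at most $C_0\sqrt\eps$ along every path of length $\eps$ in $\T\setminus\Sigma_k$.
\end{itemize}
\end{definition}

For a regular index define, near the $i$-th tip,
\[
\Psi_k(s,y)=\big(s,\,y+\phi_k(q_{k,i}-r)\big),\qquad r=|(s-q_{k,i},y)|,
\]
and let $\Psi_k$ be the identity elsewhere. In all our uses $q_{k,i}-m_{k,i}$ is small. Then $\Psi_k$ is bi-Lipschitz, $|\nabla\Psi_k-\mathrm{Id}|\le\delta$ in coordinates, and $\Psi_k(K(q_k))=\Sigma_k$. We set
\[
\hat u_k=u_k\circ\Psi_k,\quad z_k=\hat u_k\circ\Phi_{q_k}-w(t_k),\quad a_k=q_k-p(t_k),\quad\cN_k=\|z_k\|_V^2+|a_k|^2+\int|\phi_k'|^2 .
\]
We call a regular index \emph{close} if we can write $z_k=z^\flat+z^\sharp$ with
\begin{equation}\label{close}
\|z^\flat\|_{\cD}+|a_k|\le\eta,\qquad\|z^\sharp\|_V^2+\int|\phi_k'|^2\le\eta\eps .
\end{equation}
The index $0$ is close if $C_0$ is large.

\section{Preliminary estimates}\label{secpre}

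This section is devoted to a single step of the scheme.

\begin{theorem}\label{onestep}
There is $C_0$ such that the following holds for $\delta$ small and $L$ large, and then for $\eta$ and $h$ small. If $0,\dots,k-1$ are close and $t_k\le T$, then $k$ is regular and
\begin{equation}\label{growth}
E(u_k;B_r(x))+h\int_{B_r(x)}f_k^2\le Cr\qquad\text{for all }x\text{ and }r\ge\eps .
\end{equation}
\end{theorem}

It will follow from a description of the minimizers whose data are close to one of three models.

\begin{proposition}\label{models}
Let $v_j$ be minimizers in $B_{R_j}$, $R_j\to\infty$, with data $g_j$. Suppose that $g_j-\bar g_j$ is bounded in $L^\infty_{\rm loc}$ and tends to zero in $L^2_{\rm loc}$, with $\bar g_j$ as below. Then in each fixed disc, for large $j$, $v_j$ is bounded and the following hold.
\begin{itemize}
\item[(a)] If $\bar g_j=0$, then $v_j$ has no jumps.
\item[(b)] Let $\bar g_j=\pm A_j$ on $\{\pm(x_2-\bar\phi_j(x_1))>0\}$, where $A_j\to\infty$, $\bar\phi_j(0)=0$ and $\operatorname{Lip}\bar\phi_j\to0$. Let $g_j$ be continuous off the graph of $\bar\phi_j$. Then $\overline{J_{v_j}}$ is the graph of a function $\phi_j\to0$ in $C^1$, and $\pm\phi_j''\ge2$ on $\{\pm(\phi_j-\bar\phi_j)>0\}$.
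\item[(c)] If $\bar g_j=U$, then $\nabla v_j\to\nabla U$ in $L^2$. The set $\overline{J_{v_j}}$ is the graph over $\{x_1\le q_j\}$, $q_j\to0$, of a function $\phi_j\to0$ in $C^1$, and $d(0+)=1$ at its endpoint.
\end{itemize}
\end{proposition}

\subsection{Three comparison lemmas}
The first lemma is De Giorgi's joining argument, without a bound in $L^\infty$.

\begin{lemma}\label{paste}
Let $v_j$ be minimizers, and let $\cF_j(v_j;Q_{r'})$ and $\cF_j(\tilde v_j;Q_{r'})$ be bounded, where $\cF_j$ has the datum of $v_j$. If $r<r'$ and $v_j-\tilde v_j\to0$ in measure on $Q_{r'}\setminus Q_r$, then $\cF_j(v_j;Q_r)\le\cF_j(\tilde v_j;Q_{r'})+o(1)$.
\end{lemma}
\begin{proof}
Let $z_j=v_j-\tilde v_j$. Divide $Q_{r'}\setminus Q_r$ into $n$ frames of equal width, and choose one, $S$, on which both energies are at most $C/n$. Shrinking it by at most one half, we may assume that $z_j\to0$ in measure on its inner boundary. Since $\int_{S\cap\{1<|z_j|<2\}}|\nabla z_j|\to0$, the coarea formula gives $t\in(1,2)$ such that $G=S\cap\{|z_j|>t\}$ satisfies $\Ha(S\cap\pa^*G\setminus J_{z_j})\to0$.

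Take as competitor $\tilde v_j$ inside the frame, $v_j$ outside it and on $G$, and $\tilde v_j+\chi z_j$ on $S\setminus G$, where $\chi$ rises from $0$ to $1$ across $S$. Its energy on $\overline S$ is at most $C/n+o(1)$. Let $n\to\infty$.
\end{proof}

\begin{lemma}\label{nojump}
Let $v$ be a minimizer in $Q_r$, $r\le1$, with $\operatorname{osc}g\le C_*$. If $\cF(v;Q_r)/r$ is small in terms of $C_*$, then $v$ is bounded and has no jumps in $Q_{r/4}$.
\end{lemma}
\begin{proof}
We may assume $|g|\le C_*$. For some $t\in(r/2,r)$, $v$ has no jump on $\pa Q_t$ and $\int_{\pa Q_t}|\nabla v|^2+(v-g)^2\le1$. Thus $v^2\le C/r$ on $\pa Q_t$, and by truncation in $Q_t$. Hence $r^{-1/2}v(r\,\cdot)$ is a $C$-minimizer in $Q_{1/2}$, and (R1) applies.
\end{proof}

A jump of size $A$ is almost minimal only at scales below $A^{-2}$. The next lemma carries the smallness of the excess down to that scale.

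\begin{lemma}\label{decay}
There are universal $\theta\in(0,1/4)$, $\Lambda$ and $\sigma_0$ with the following property. Let $v$ be a minimizer in $Q_r$ whose datum satisfies $|g-\bar g|\le C_*$, where $\bar g=\pm A$ above and below a $\delta'$-Lipschitz graph through the origin. Suppose that
\[
\sigma\le\sigma_0,\qquad r\ge\Lambda A^{-2},\qquad\cF(v;Q_r)\le(2+\sigma)r,
\]
and that $r,\delta',1/A$ are small in terms of $\sigma$ and $C_*$. Then $\cF(v;Q_{r'})\le(2+\sigma)r'$ for some $r'\in(\theta r,2\theta r)$. Moreover $|v|\le2A$ in $Q_{3r/4}$, the vertical sections of $Q_r$ outside a set of measure $\sigma r$ contain exactly one jump, and for $2\delta'\le\kappa\le1$
\begin{equation}\label{flat}
\int_{Q_r}|\nabla v|^2+(v-g)^2\le2\sigma r,\qquad\Ha\big(J_v\cap Q_r\cap\{|x_2|>\kappa r\}\big)\le\frac{C\sigma r}\kappa .
\end{equation}
\end{lemma}
\begin{proof}
Replace $v$ by $r^{-1/2}v(r\,\cdot)$. The fidelity term acquires the factor $\lambda=r^2$, and $A$ becomes $\mathsf a=A/\sqrt r$, with $\lambda\mathsf a^2\ge\Lambda$. We write $o(1)$ for quantities that vanish with $r,\delta',1/A$. For example, $\lambda|g-\bar g|^2=o(1)$. In this proof $C$ is universal.

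\emph{Step 1: slicing.} Let $\mathsf n(x_1)$ be the number of jumps on a vertical section, and let $\mathsf e(x_1)$ be the integral over it of $|\nabla v|^2+\lambda(v-g)^2$. If $\mathsf e\le2$, then $v$ oscillates by at most $2$ between jumps. Hence $\mathsf n=0$ forces $\mathsf e>2$ when $\Lambda$ is large. Call the section good if $\mathsf n=1$ and $\mathsf e\le1$. On all other sections $\mathsf n+\mathsf e\ge2$. The hypothesis reads
\[
\int_{-1}^1(\mathsf n+\mathsf e-1)\,dx_1+\int_{J_v}(1-|\nu_2|)\,d\Ha\le\sigma .
\]
So $\int\mathsf e\le2\sigma$, the bad sections have measure at most $\sigma$, and the integral of $\mathsf n$ over them is at most $2\sigma$. On a good section $|v-g|\ge\mathsf a$ between the jump and the graph, so their distance is at most $\mathsf e/\Lambda$. This proves \eqref{flat}.

We will have $1/\Lambda+\delta'\le\theta/20$, so that $\Ha(J_v\cap\{|x_2|>\theta/2\})\le3\sigma$. Call $t\in(\theta,1)$ good if the sections $x_1=\pm t$ are good, and the segments $x_2=\pm t$ carry no jump and Dirichlet integral at most one. The other $t$ have measure at most $C\sigma$. The good horizontal and vertical segments cross each other. Hence there are numbers $m^\pm$ and a universal $M$ such that $|v-m^\pm|<M$ on their upper and lower parts, respectively. The bound on $\int\mathsf e$ gives
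\begin{equation}\label{mpm}
\lambda(m^\pm\mp\mathsf a)^2\le C\sigma+o(1).
\end{equation}
Truncation in a good square now shows that $|v|\le2\mathsf a$ in $Q_{3/4}$.

\emph{Step 2: decay of a truncated Dirichlet integral.} Let $\mathsf b(v)$ be the sum of the truncations of $v-m^+$ and $v-m^-$ at the levels $\pm M$. Let $S(v)$ equal $0$ for $v\le m^-+M$, equal $1$ for $v\ge m^+-M$, and be affine in between. Put $D(t)=\int_{Q_t}\mathsf b'(v)|\nabla v|^2$.

For good $t$ the two jumps cut $\pa Q_t$ into two arcs of length at most $4.1\,t$. Choose bounded constants so that $\zeta=\mathsf b(v)-c_0-c_1S(v)$ has mean zero on both arcs. We test the equation of $v$ in $Q_t$ with $\zeta$. Since $S'=o(1)$ and $\lambda\int|v-g|=o(1)$, Wirtinger's inequality gives, for almost every good $t$,
\[
D(t)\le\int_{\pa Q_t}\zeta\,\pa_\nu v+o(1)\le\frac{4.1\,t}{2\pi}\int_{\pa Q_t}|\nabla v|^2+o(1)\le\frac23\,tD'(t)+o(1).
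\]
If $\sigma_0\ll\theta$, it follows that $D(2\theta)\le C\theta^{3/2}\sigma+o(1)$.

\emph{Step 3: comparison.} Choose a good $t\in(\theta,2\theta)$ with $D'(t)\le C\theta^{1/2}\sigma+o(1)$ and $\mathsf e(\pm t)\le C\sigma/\theta$. Extend the traces on the two arcs to functions $v^\pm\in H^1(Q_t)$ with $|v^\pm-m^\pm|\le M$ and Dirichlet integral at most $CtD'(t)$. Use $v^+$ above the graph and $v^-$ below it. This competitor jumps only on the graph and on two segments of $\pa Q_t$ of total length at most $C\sigma/(\theta\Lambda)$. By \eqref{mpm}, the energy of $v$ in $Q_t$ is at most
\[
2t+C\sigma\big(\theta^{3/2}+\theta^2+(\theta\Lambda)^{-1}\big)+o(1).
\]
This is at most $(2+\sigma)t$ if we take $\theta$ small and then $\Lambda$ large.
\end{proof}

\subsection{The three models}

\begin{proof}[Proof of Proposition \ref{models}]
By \eqref{upper} with $\tilde v=\bar g_j$, we have $\limsup_j\cF_j(v_j;B_R)\le CR$ for every $R$.

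\emph{Step 1: in cases {\rm(a)} and {\rm(b)}, $v_j-\bar g_j\to0$ locally in measure.} In case (a), let $\mathsf b(v)$ be the truncation of $v$ at $\pm1$. In case (b), let it be the truncation of $v\mp A_j$ when $\pm v\ge A_j/2$, and affine in between. Then $\mathsf b'\ge-o(1)$. Outside a set of locally vanishing measure, $\mathsf b(v_j)$ is the truncation of $v_j-\bar g_j$. Let $\zeta$ be a cutoff between $B_R$ and $B_{2R}$. Testing the equation with $\mathsf b(v_j)\zeta^2$ gives
\[
\|\mathsf b(v_j)\zeta\|^2\le2\|\mathsf b(v_j)\zeta\|\,\|\nabla\zeta\cdot\nabla v_j\|+o(1).
\]
Thus $\limsup\|\mathsf b(v_j)\zeta\|^2\le C/R$ for every $R$, which proves the step.

Lemma \ref{paste} with $\tilde v_j=\bar g_j$ now gives, for every square $Q$, that $\cF_j(v_j;Q)\to0$ in case (a) and $\limsup\cF_j(v_j;Q)\le\Ha(\overline Q\cap\{x_2=0\})$ in case (b). Assertion (a) follows from Lemma \ref{nojump}.

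\emph{Step 2: proof of {\rm(b)}.} Fix $\sigma$ small and then $r_0$ small. For large $j$, Lemma \ref{decay} applies in the squares of half-side $r_0$ centered on the graph of $\bar\phi_j$ in a given disc. We iterate it until the last radius $r_*\ge\Lambda A_j^{-2}$, which is at most $\Lambda A_j^{-2}/\theta$. By \eqref{flat} at the intermediate radii, Step 1 and Lemma \ref{nojump}, there are no jumps at vertical distance greater than $r_*/4$ from the graph.

Now let $\sigma=\sigma_j\to0$ slowly, choose any centers on the graph, and rescale the last square to $Q_1$. In the notation of Lemma \ref{decay}, $\Lambda\le\lambda\mathsf a^2\le\Lambda/\theta$. The rescaled functions are therefore $C$-minimizers in $Q_{3/4}$, and they satisfy the hypotheses of (R2). This gives the graph property and $\phi_j\to0$ in $C^1$.

Their Laplacians are $O(\lambda\mathsf a)\to0$. By the Schauder estimates for the Neumann problem, their gradients tend to zero uniformly in $Q_{1/2}$, and by \eqref{flat} their values on the two sides are $\pm(1+o(1))\mathsf a$. Off the old graph the datum is continuous, so the curvature equals the jump of $|\nabla v|^2+\lambda(v-g)^2$; see \cite[Section 7.4]{AFP}. Where the new graph lies above the old one, lowering it decreases the fidelity term at the rate $(4+o(1))\lambda\mathsf a^2$. Scaling back, we get $\phi_j''\ge3A_j^2$ there. The other sign is symmetric.

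\emph{Step 3: convergence in case {\rm(c)}.} By the compactness theorem in $GSBV$ \cite[Theorem 4.36]{AFP}, a subsequence converges almost everywhere to some $v$. By lower semicontinuity and Lemma \ref{paste}, $v$ is a minimizer in $\R^2$ with datum $U$, and each of the three terms of the energy converges locally.

Apply (a) and (b) to translates of $v$ by points tending to infinity, after subtracting constants. Outside a large disc, $v$ is locally bounded and its crack is the graph over the negative axis of a function $\phi$. We have $\phi\to0$ at $-\infty$, and $\pm\phi''\ge2$ where $\pm\phi>0$. Hence $\phi=0$ near $-\infty$. By truncation, $v$ is locally bounded everywhere.

Outside a disc, $z=v-U$ thus solves $\Delta z=z$ off the half-line, and $\|z\|_{H^1(B_R)}^2\le CR$. Testing with $ze^{-||x|-R|}$ times a fixed cutoff shows that the $H^1$ norm of $z$ on the slit annulus $B_{R+1}\setminus B_R$ tends to zero. Let $\chi$ be a cutoff between $B_R$ and $B_{R+1}$. We compare $v$ with $U+(1-\chi)z$ and, by (R4), $U$ with $U+\chi z$. As $R\to\infty$,
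\[
\cF(v;B_{R+1})\le E(U;B_{R+1})+o(1)\le E(v;B_{R+1})+o(1).
\]
So $v=U$. Consequently $\nabla v_j\to\nabla U$ in $L^2_{\rm loc}$, and the length measures converge. In particular, there are circles of radius in $(R,2R)$ on which $v_j$ has at most one jump and bounded $H^1$ norm. By truncation the $v_j$ are locally uniformly bounded. By (R1) the cracks converge in the Hausdorff distance. Thus (R3) applies near the origin and (R2) away from it.

\emph{Step 4: the arc does not turn near its tip.} Use polar coordinates centered at the tip. Let $\varsigma(r)$ be the angle between the arc and the radial direction, which is uniformly small by (R3). Translating $B_r$ by $t$ changes the fidelity term by $O(|t|r)$. The corresponding inner variation gives $J(r)=\cos\varsigma(r)+O(r)$ for almost every $r$. Also $d=I+O(r)$ and $\alpha_0=O(r^2)$. We insert in \eqref{fourier} the inequality $2|\beta_m\alpha_{m+2}|\le\frac{m+2}m\beta_m^2+\frac m{m+2}\alpha_{m+2}^2$, and obtain $d-J\le2rd'+Cr$. That is,
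\[
2\Big(\frac{d-1}{\sqrt r}\Big)'\ge\frac{1-\cos\varsigma}{r^{3/2}}-\frac C{\sqrt r}.
\]
By \eqref{bonnet}, $d\ge1-Cr$. Hence $\int_0^1\varsigma^2r^{-3/2}dr\le C$, and the polar angle of the arc varies on $(0,s)$ by at most $C\int_0^s|\varsigma|\,dr/r\le Cs^{1/4}$, uniformly in $j$. Together with (R2) outside $B_s$, this proves (c).
\end{proof}

\subsection{One step of the scheme}

\begin{proof}[Proof of Theorem \ref{onestep}]
By \eqref{Dbounds} and \eqref{close}, $E(u_{k-1};B_r(x))\le Cr$ for $r\ge\eps$. So \eqref{growth} follows from \eqref{upper}, with a constant independent of $C_0,\delta,L$.

Suppose that (i) is known for $k$. Then $\hat u_k$ solves a uniformly elliptic conormal problem off $K(q_k)$. By the local boundedness estimate, the oscillation in (iii) is at most $C(\|\nabla u_k\|_{L^2(B_{4\eps})}+\eps\|f_k\|_{L^2(B_{4\eps})})\le C\sqrt\eps$. This fixes $C_0$, and it remains to prove (i) and (ii).

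\emph{Claim 1: if $\delta,1/L,\eta,h$ are small, then at distance at least $L\eps/2$ from the old tips $\Sigma_k$ is a $C^1$ normal graph over $K(q_{k-1})$, and there}
\begin{equation}\label{convex}
\pm\phi_k''\ge1/\eps\qquad\text{on }\{\pm(\phi_k-\phi_{k-1})>0\}.
\end{equation}
We argue along a sequence on which the four parameters tend to zero, and rescale by $\eps$ around a point at distance $\ell\ge L\eps/2$ from the old tips. By \eqref{Dbounds}, \eqref{nondeg} and \eqref{close}, the Dirichlet integral of the rescaled datum tends to zero locally. Its oscillation is controlled by (iii). If the old crack escapes to infinity, we are in case (a) of Proposition \ref{models}.

Otherwise we center on the old crack and compare the means of $u_{k-1}$ over two discs of radius $\eps/2$, one on each side. The contribution of $w+z^\flat$ to their difference is at least $c\sqrt\ell-C\sqrt\eps$ in modulus. That of $z^\sharp$ is at most $C\sqrt\eps\log(\ell/\eps)$, by the Poincar\'e inequality along a chain of $C\log(\ell/\eps)$ discs. The chain goes around the tip if $\ell$ is small, and up to unit scale on each side otherwise. Hence the rescaled jump tends to infinity, and we are in case (b). The rescaled curvature of $\Gamma$ is $O(\eps)$, so the claim follows.

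Now fix $\delta<1/4$ and $L$. As $\eta,h\to0$, the datum rescaled around an old tip converges to $U$ up to constants, by \eqref{nondeg} and \eqref{close}. We apply Proposition \ref{models}(c). For small $\eta$ and $h$, within distance $4L\eps$ of the old tip, $\Sigma_k$ is a graph with one endpoint, $|\phi_k'|\le\delta$, $|q_k-q_{k-1}|\le\eps$ and $d(0+)=1$.

\emph{Claim 2: $|\phi_k'|\le\delta$ everywhere.} Otherwise, say, $\phi_k'$ has a maximum greater than $\delta$ at a point $s_*$ of the region where \eqref{convex} holds. Near $s_*$ the function $\phi_k-\phi_{k-1}$ is strictly increasing. If it is nonnegative at $s_*$, then $\phi_k'$ increases to the right of $s_*$. If it is negative, then $\phi_k'$ is larger to the left. Both are impossible.

\emph{Claim 3: $|\phi_k|\le b_k$.} At a positive maximum of $\pm\phi_k-b_k$ we have $b_k'\le\delta<1/4$. So this point is at distance at least $L\eps$ from the old tips, and \eqref{convex} applies. There $\pm\phi_k>b_k\ge b_{k-1}\ge\pm\phi_{k-1}$. Hence $\pm\phi_k''\ge1/\eps>b_k''$ nearby, a contradiction.
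\end{proof}

\section{Iteration}\label{seciter}

In this section $0,\dots,n-1$ are close and $t_n\le T$. Thus $n$ is regular, and \eqref{growth} holds for $k\le n$.

\subsection{The weighted relative energy}
Set
\[
\omega=\exp\Big(\sum_i\dot p_i\chi_is\Big),\qquad W=\nabla\log\omega,\qquad Z=\dot p\cdot X,\qquad\xi=\Delta u+W\cdot\nabla u .
\]
The field $W$ is tangent to $\Gamma$, and $W-Z=O(|y|)$ near each $\Gamma_i$. Since
\begin{equation}\label{xi}
\xi=\dot w\circ\Phi_{-p}+(W-Z)\cdot\nabla u,
\end{equation}
we have $\xi\circ\Phi_p\in C^1([0,T];V)$. In particular $\xi$ is bounded in $L^8$. Define
\[
\cR(t,v)=\int\omega\,d(\mu_v-\mu_{u(t)})+2\int\omega\xi\,(v-u(t)),\qquad
\cG(t,z,a)=\cR\big(t,(w(t)+z)\circ\Phi_{-p(t)-a}\big).
\]
For functions of the form $\tilde w\circ\Phi_{-q}$ with $\tilde w\in V$, we always count the whole of $K(q)$ in the length term.

Let $q=p+a$ and $v=(w+z)\circ\Phi_{-q}$, and let $x_i$ be the tips of $K(q)$. With $Y=a'\cdot X$ and $\psi=z'\circ\Phi_{-q}$, the differential in $(z,a)$ is
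\begin{multline}\label{dG}
d\cG[z',a']=\sum_ia_i'\,\omega(x_i)\\
+\int|\nabla v|^2\dv(\omega Y)-2\omega\nabla v\cdot\nabla Y\,\nabla v+2\omega\nabla v\cdot\nabla\psi+2\omega\xi(\psi-Y\cdot\nabla v).
\end{multline}
If $\Delta v\in L^2$ off some crack, and $\psi$ is $H^1$ off the same crack, the integral equals
\begin{equation}\label{dG2}
\cT(v;\omega Y)-2\int\omega\,(\Delta v+W\cdot\nabla v-\xi)(\psi-Y\cdot\nabla v).
\end{equation}
By \eqref{rellich}, $\cG$ and $d\cG$ vanish at $(z,a)=0$ for all $t$.

Both $\cG$ and $\pa_t\cG$ have bounded second derivatives in $(z,a)$ on bounded sets. For the energy this follows by a change of variables. The other term has the form $\int\zeta(t)\,(w(t)+z)\circ\Phi_{-a}$ with $\zeta\in C^1([0,T];V)$, and we let one derivative in $a$ fall on each factor. Hence
\begin{equation}\label{quad}
|\pa_t\cG(t,z,a)|\le C(\|z\|_V^2+|a|^2).
\end{equation}

Evaluating the solution at $t_k$, we write $\cR_k=\cR(t_k,u_k)$, $e_k=u_k-u(t_k)$ and
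\[
\gamma_k=f_k+W\cdot\nabla u_k-\xi,\qquad\Xi_k^2=\int\omega\gamma_k^2,\qquad\Pi_k=2\int\omega\gamma_k(\xi-W\cdot\nabla u_k).
\]
Thus $\gamma_k$ is the error in the discrete velocity, seen from a frame that follows the tips. By \eqref{growth},
\begin{equation}\label{fbound}
|\Pi_k|\le C\Xi_k,\qquad\|f_k\|_{L^2(B_r(x))}\le C(\sqrt r+\Xi_k)\quad\text{for }r\ge\eps .
\end{equation}

\subsection{The size of the bent region}
A \emph{stage} of the $i$-th tip is a nonempty set
\[
S=\{k<n:\ -(j+1)\eps<m_{k,i}\le-j\eps\},\qquad j=0,1,2,\dots
\]
It is an interval of integers. Its duration, radius and center are
\[
\tau_S=h\,\#S,\qquad r_S=\max_{k\in S}q_{k,i}+(j+L+4)\eps,\qquad x_S=(-j\eps,0).
\]
Since $p_i$ decreases and $|a_k|\le\eta$, we have $L\eps\le r_S\le2\eta+C\eps$. For $k\in S$, Definition \ref{defreg} shows that near this tip $\phi_k$ and $\phi_{k+1}$ are supported within distance $r_S$ of their endpoints. It also shows that $\Sigma_k$ and $\Sigma_{k+1}$ coincide there outside $B_{2r_S}(x_S)$.

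Let $\rho_k$ be the largest radius of the $N$ stages containing $k$, and put $\rho_n=\rho_{n-1}$. Then $\Psi_k$ is the identity outside discs of radius $\rho_k$. By \eqref{growth} and the Poincar\'e inequality,
\begin{equation}\label{basic}
\|u_k-\hat u_k\|^2\le C\rho_k^3,\qquad\|e_k\|^2\le C(\cN_k+\rho_k^3),\qquad\|(W-Z)\cdot\nabla e_k\|^2\le C(\cN_k+\rho_k).
\end{equation}
The last bound uses that $W-Z$ vanishes along the paths of the tips, so that $q\mapsto(W-Z)\cdot\nabla(w\circ\Phi_{-q})$ is Lipschitz with values in $L^2$.

\begin{lemma}\label{stage}
Let $\kappa>0$. If $\eta$ and $h$ are small, then every stage satisfies
\[
(r_S+\tau_S)^2\le\kappa\sum_{k\in S}h\,\Xi_k^2+C\eps^2,
\]
with $C$ independent of $\kappa$.
\end{lemma}
\begin{proof}
We drop the index $i$. Let $k_0=\min S$, so that $q_{k_0}=m_{k_0}$. Let $\ell=\max_S(a_k-a_{k_0})$, attained at $k_1$. For $k\in S$,
\[
a_k-a_{k_0}\ge q_k+j\eps+c(t_k-t_{k_0}),\qquad q_k+j\eps\ge-\eps .
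\]
Hence $r_S+\tau_S\le C(\ell+\eps)$, and we may assume $\eps\le\ell\le2\eta$.

Fix $\zeta\in C_c^\infty(B_{1/2}(0,1))$ with mean zero such that $\Theta(b)=\int U(s-b,y)\zeta$ satisfies $\Theta'(0)=1$. For a large $M$ let $R=M\ell$ and
\[
F_k=R^{-2}\int u_k\,\zeta\Big(\frac{s-p(t_k)-a_{k_0}}R,\frac yR\Big)\,ds\,dy .
\]
On the support of the integrand $u_k=\hat u_k$. By \eqref{nondeg} and \eqref{close},
\[
F_k=\sqrt R\;\Theta\big((a_k-a_{k_0})/R\big)+O\big(R+\eta\sqrt R+\sqrt{\eta\eps}\big).
\]
Thus $F_{k_1}-F_{k_0}\ge\frac12\sqrt{\ell/M}$ if $\eta$ is small in terms of $M$.

On the other hand, $F_k-F_{k-1}$ equals $h$ times the analogous average of $f_k+\dot p\,\pa_su_k$, up to $O(h^2/R^2)=O(h)$. On the support this function is $\gamma_k+\xi+O(R|\nabla u_k|)$. Therefore $|F_k-F_{k-1}|\le Ch(\Xi_k/R+R^{-1/4})$. Summing and using $\tau_S\le C\ell$, we get
\[
\tfrac12\sqrt{\ell/M}\le\frac C{M\sqrt\ell}\Big(\sum_Sh\,\Xi_k^2\Big)^{1/2}+C\ell^{3/4}.
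\]
For small $\eta$ the last term is absorbed, and $\ell^2\le\frac CM\sum_Sh\,\Xi_k^2$.
\end{proof}

\subsection{Coercivity}

\begin{lemma}\label{coercive}
If $\delta,\eta,h$ are small, there are $c,C_1$ with the following property. Let $k\le n$ and $\|z^\flat\|_V+|a^\flat|\le\eta$. Put $z'=z_k-z^\flat$ and $a'=a_k-a^\flat$, and let $O$ be the union of the discs of radius $2\rho_k$ at the tips of $K_0$. Then, at time $t_k$,
\begin{multline}\label{coer}
c\Big(\|z'\|_V^2+|a'|^2+\int|\phi_k'|^2\Big)\le\cR_k-\cG(z^\flat,a^\flat)-d\cG(z^\flat,a^\flat)[z',a']\\
+C_1\Big(\|z'-a'\cdot Dw\|^2+\rho_k^2+\int_O|\nabla z^\flat|^2\Big).
\end{multline}
Moreover,
\begin{equation}\label{coer2}
|\cR_k-\cG(z_k,a_k)|\le C\Big(\int|\phi_k'|^2+\int_O|\nabla z_k|^2+\rho_k^2\Big).
\end{equation}
\end{lemma}
\begin{proof}
Write $\rho=\rho_k$. We first compute $\cR_k-\cG(z_k,a_k)=\cR(t_k,u_k)-\cR(t_k,\hat u_k)$, which is a sum over the tips. The term with $\xi$ is $O(\rho^2)$, by \eqref{basic} and $\xi\in L^4$. Freezing the weight and the metric in $B_{2\rho}$ also costs $O(\rho^2)$, by \eqref{growth}.

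In coordinates centered at the tip $x_i$ of $K(q_k)$, let $\varphi(r)=\phi_k(q_{k,i}-r)$ and $\hat u_k=U+\zeta$. Under the change of variables $\Psi_k$, the Dirichlet integrand of $u_k$ becomes
\[
(1+\pa_y\varphi)|\nabla\hat u_k|^2-2\pa_y\hat u_k\,\nabla\varphi\cdot\nabla\hat u_k+\frac{|\nabla\varphi|^2(\pa_y\hat u_k)^2}{1+\pa_y\varphi}.
\]
Introduce the field
\[
P=\pa_y\varphi\,\nabla U-\pa_yU\,\nabla\varphi-(\nabla\varphi\cdot\nabla U)(0,1)=-\frac{\varphi'(r)}{\sqrt{2\pi r}}\Big(\cos\frac\theta2,\sin\frac\theta2\Big).
\]
We have $P\cdot\nabla U=0$, $\int|P|^2=\int\varphi'^2dr$ and $\int|\nabla\varphi|^2(\pa_yU)^2=\frac12\int\varphi'^2dr$. The length increases by $(\frac12+O(\delta))\int\varphi'^2dr$. So the contribution of this tip is
\begin{equation}\label{bend}
\omega(x_i)\int_{B_{2\rho}}\Big(|\nabla\zeta+P|^2-|\nabla\zeta|^2+O(\delta)\big(|\nabla\zeta|^2+|P|^2\big)\Big)+O(\rho^2).
\end{equation}
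Since $\zeta=z_k+w_{\rm reg}$ and $\nabla w_{\rm reg}$ is bounded, \eqref{coer2} follows.

\emph{Claim: $\|P\|\le C\|\nabla\zeta+P\|_{L^2(B_{2\rho})}$.} Use the variable $\varrho=\log r$ and let $\alpha=\varphi'\sqrt{r/2\pi}$, so that $\|P\|^2=2\pi\int\alpha^2d\varrho$. Let $\beta\in H^1(\R)$ solve $\pa_\varrho\beta+\beta/2=\alpha$. Cut it off on $\rho<r<2\rho$, where $\alpha=0$. Then $\|\beta\|_{H^1(\R)}\le C\|P\|$. The function $\beta\sin\theta$ vanishes on the slit and on $\pa B_{2\rho}$, so its rotated gradient is orthogonal to $\nabla\zeta$. Hence
\[
\int(\nabla\zeta+P)\cdot\nabla^\perp(\beta\sin\theta)=\frac83\int\alpha\Big(\pa_\varrho\beta+\frac\beta2\Big)d\varrho=\frac83\int\alpha^2d\varrho,
\]
and the claim follows.

By Taylor's formula,
\[
\cG(z_k,a_k)=\cG(z^\flat,a^\flat)+d\cG(z^\flat,a^\flat)[z',a']+\int\omega|\nabla(z'\circ\Phi_{-q_k})|^2+O\big(|a'|\|z'\|_V+|a'|^2\big).
\]
We add \eqref{bend}. In $B_{2\rho}$ we have $|\nabla z'|^2\ge(1-\delta)|\nabla\zeta|^2-C(1+|\nabla z^\flat|^2)$. By the claim, the integrals together are at least $c(\|\nabla z'\|^2+\int|\phi_k'|^2)-C(\rho^2+\int_O|\nabla z^\flat|^2)$. Lemma \ref{interp} now gives \eqref{coer}.
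\end{proof}

We have $(\hat u_k-u(t_k))\circ\Phi_{q_k}=z_k-a_k\cdot Dw+o(|a_k|)$ in $L^2$. So the choice $(z^\flat,a^\flat)=0$ gives
\begin{equation}\label{coer0}
c\,\cN_k\le\cR_k+C(\|e_k\|^2+\rho_k^2).
\end{equation}

\subsection{A one-sided Griffith inequality}
In view of \eqref{rellich}, we define the discrete energy release rates and their defect by
\[
G_{k,i}=-\cT(u_k;X_i),\qquad\cJ_k=\sum_i|G_{k,i}-1| .
\]

\begin{lemma}\label{griffith}
Let $k\le n$, let $\rho\ge\rho_k$ be small, and put $\cE=\rho+\sqrt\rho\,(\Xi_k+\Xi_k^2)$. Let $d_i$ be the function $d$ of $u_k$ on Euclidean discs centered at the $i$-th tip of $\Sigma_k$. Then
\[
1-C\cE\le d_i(\rho)\le G_{k,i}+C\cE,\qquad\cT(u_k;\omega(t)X_i)=-\omega(t,x_i)G_{k,i}+O(\cE),
\]
for all $t\in[0,T]$, where $x_i$ is the $i$-th tip of $K(q_k)$.
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{bonnet}, \eqref{fbound} and $d_i(0+)=1$. Write $v=u_k$ and use coordinates centered at $x_i$. Outside $B_\rho$ the crack is the negative axis. Let $R_0$ be a large constant, and choose $r\in(R_0\rho,2R_0\rho)$ with $\int_{\pa B_r}|\nabla v|^2\le C$. We compute $I(r)$ and $J(r)$ in the flat metric of the coordinates. The divergence theorem outside and inside $B_r$, with \eqref{growth} and \eqref{fbound}, gives
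\[
\cT(v;\omega X_i)=-\omega(x_i)J(r)+O(\cE),\qquad I(r)=\frac1r\int_{B_r}|\nabla v|^2+O(\cE),\qquad|\alpha_0|\le Cr(1+\Xi_k).
\]
The first formula also holds with $\omega=1$, which proves the last assertion. Two claims remain.

\emph{Claim 1: $J(r)\ge I(r)-C\cE$.} By \eqref{fourier} and Young's inequality,
\[
I(r)-J(r)\le\frac Cr\Big(\alpha_0^2+\sum_{m\ge2}m\,\alpha_m^2\Big).
\]
Let $\tilde f$ be the flat Laplacian of the product of $v$ with a fixed radial cutoff. By the $H^2$ estimate on slit annuli, \eqref{growth} and \eqref{fbound},
\[
\|\tilde f\|_{L^2(B_r^c)}\le C(1+\Xi_k),\qquad\|\tilde f\|_{L^2(B_{2s}\setminus B_s)}\le C(\sqrt s+\Xi_k)\quad\text{for }s\ge r .
\]
In terms of Fourier coefficients the equation reads $(r^{-m/2}\alpha_m)'=\frac12r^{1-m/2}\tilde f_m$. Thus
\[
\alpha_m(r)=-\frac12\int_r^\infty(r/s)^{m/2}\tilde f_m(s)\,s\,ds .
\]
For $m\ge3$ we have $\int_r^\infty(r/s)^ms\,ds=r^2/(m-2)$, so $\sum_{m\ge3}m\alpha_m^2\le Cr^2(1+\Xi_k^2)$. A dyadic sum gives $|\alpha_2|\le Cr(1+\Xi_k|\log r|)$. This proves the claim.

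\emph{Claim 2: $r^{-1}\int_{B_r}|\nabla v|^2\ge d_i(\rho)-C\cE$.} The two discs have different centers, and we must join them without loss. The metric only contributes factors $1+O(\rho)$. Take $\rho$ as the unit of length and put $R=r/\rho$. The true tip is $x_0=(0,b)$ with $|b|\le\delta$. Define
\[
\mathsf u=\log|x-x_0|+b\,\zeta_1(x)+\zeta_2(|x|/R)\log\frac{|x|}{|x-x_0|}.
\]
Here $\zeta_2=0$ on $[0,1/2]$ and $\zeta_2=1$ on $[3/4,\infty)$. The function $\zeta_1\le0$ vanishes in the lower half-plane, is smooth in the closed upper one, is supported in $B_1(-3,0)$, and is negative at $(-3,0)$. Thus $\mathsf u$ jumps only across the crack. Integrating the cross term by parts,
\[
\int_{\{0<\mathsf u<\log R\}}|\nabla\mathsf u|^2=2\pi\log R+b^2\Big(\int|\nabla\zeta_1|^2+2\int\frac{\zeta_1(s,0^+)}{s^2+b^2}\,ds\Big)+O\Big(\frac{b^2}{R^2}\Big).
\]
Indeed, the contribution of $\zeta_2$ is a smooth even function of $b/R$ that vanishes at zero. We multiply $\zeta_1$ by a small constant to make the bracket negative, and then choose $R_0$ large. The integral is then at most $2\pi\log R$. Let $\ell(t)=\int_{\{\mathsf u=t\}}|\nabla\mathsf u|$. The coarea formula and the Cauchy--Schwarz inequality give
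\begin{equation}\label{modulus}
\int_0^{\log R}\frac{2\pi}{\ell(t)}\,dt\ge\log R .
\end{equation}
For small $\delta$ each level set is a single arc with both ends on the crack. Put $D(t)=\int_{\{\mathsf u<t\}}|\nabla v|^2$, and let $\bar v$ be the mean of $v$ on the arc for the measure $|\nabla\mathsf u|\,d\Ha$. Wirtinger's inequality for this measure gives $\int_{\{\mathsf u=t\}}(v-\bar v)\pa_\nu v\le\frac\ell{2\pi}D'$. In the original units we obtain
\[
D\le(1+C\rho)\frac\ell{2\pi}D'+C\rho\sqrt D\,\|f_k\|_{L^2(B_r)} .
\]
Integrating and using \eqref{modulus}, we get $\sqrt{D(\log R)/r}\ge\sqrt{D(0)/\rho}-C\cE$. Both ratios are bounded, so the claim follows.
\end{proof}

\subsection{The energy estimate}
We split $\cR_{k+1}-\cR_k$ into a change of $t$ and a change of the function.

\begin{lemma}\label{static}
For $k<n$, if $\eta$ and $h$ are small,
\[
\cR(t_{k+1},u_k)-\cR_k\le h\Big(\Pi_k-c\cJ_k+\tfrac18\Xi_k^2+C(\cN_k+\rho_k)\Big).
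\]
\end{lemma}
\begin{proof}
Let $t\in[t_k,t_{k+1}]$ and write $\hat u_k=(w(t)+z)\circ\Phi_{-p(t)-a}$. By the chain rule and \eqref{quad},
\[
\pa_t\cR(t,\hat u_k)=-d\cG(t,z,a)[\dot w,\dot p]+O(\cN_k+h^2).
\]
On the left and in \eqref{dG}, replace $\hat u_k$ by $u_k$, and $\dot w\circ\Phi_{-q_k}$ by $\psi=\dot w\circ\Phi_{-q_k}\circ\Psi_k^{-1}$. These changes occur in discs of radius $\rho_k$. They cost $O(\rho_k)$, by \eqref{Dbounds}, \eqref{growth} and \eqref{basic}. We then use \eqref{dG2}, and move the coefficients of its last integral to time $t_k$ at the cost $O(h(1+\Xi_k))$. This gives
\[
\pa_t\cR(t,u_k)\le-\sum_i\dot p_i\big(\omega(x_i)+\cT(u_k;\omega X_i)\big)+2\int\omega\gamma_k(\psi-Z\cdot\nabla u_k)+C(\cN_k+\rho_k+h\,\Xi_k).
\]
Since $\dot p_i\le-c$, Lemma \ref{griffith} with $\rho=\rho_k$ bounds the first term on the right by $-c\cJ_k+C\cE$. By \eqref{xi} and \eqref{basic}, $\psi-Z\cdot\nabla u_k$ differs from $\xi-W\cdot\nabla u_k$ by at most $C\sqrt{\cN_k+\rho_k}$ in $L^2$. We conclude by Young's inequality, since $\rho_k$ is small.
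\end{proof}

For a stage $S$ let $\omega_S=(\omega-\omega(t,x_S))\zeta_S$, where $\zeta_S$ is a cutoff between $B_{4r_S}(x_S)$ and $B_{8r_S}(x_S)$. Put
\[
\Theta_k=\sum_{S\ni k}\int\omega_S(t_{k+1})\,d(\mu_{u_{k+1}}-\mu_{u_k}).
\]
We have $|\omega_S|+|\pa_t\omega_S|\le Cr_S$. Summation by parts within each stage and \eqref{growth} give
\begin{equation}\label{theta}
\sum_{k=l}^{n-1}\Theta_k\le C\sum_{S\cap[l,n)\ne\emptyset}r_S^2 .
\end{equation}

\begin{lemma}\label{jump}
For $k<n$, if $L$ is large and $\eta,h$ are small,
\[
\cR_{k+1}-\cR(t_{k+1},u_k)\le h\Big(-\tfrac12\Xi_{k+1}^2-\Pi_{k+1}+C\rho_k\Big)+\Theta_k .
\]
\end{lemma}
\begin{proof}
Write $v=u_{k+1}$ and $f=f_{k+1}$, and let $\bar\omega=\omega-\sum_{S\ni k}\omega_S$ at time $t_{k+1}$. This weight is constant on each disc $B_{4r_S}(x_S)$. Let $O$ be the union of the discs $B_{8r_S}(x_S)$. Take a cutoff $\chi$ equal to one on the discs $B_{2r_S}(x_S)$, supported in the discs $B_{4r_S}(x_S)$, and such that $|\nabla\chi|^2\le C(1-\chi)/(L^2h)$. The function $\tilde v=v-h\chi f$ jumps only on $\Sigma_k$. Minimality in each disc separately gives
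\[
\int\bar\omega\,d\mu_v+h\int\bar\omega(2\chi-\chi^2)f^2\le\int\bar\omega|\nabla\tilde v|^2+\int_{\Sigma_k}\bar\omega\,d\Ha .
\]
Next,
\[
|\nabla u_k|^2-|\nabla\tilde v|^2=-2h\nabla v\cdot\nabla((1-\chi)f)+h^2\big(|\nabla f|^2-|\nabla(\chi f)|^2\big),
\]
and the last term is at least $-h^2f^2|\nabla\chi|^2/(1-\chi^2)\ge-ChL^{-2}f^2\mathbf 1_O$. We test the equation of $v$ with $\bar\omega(1-\chi)f$ and combine the formulas:
\[
\frac1h\int\bar\omega\,d(\mu_{u_k}-\mu_v)\ge\int\bar\omega(2-\chi^2)f^2+2\int f\,\nabla\bar\omega\cdot\nabla v-\frac C{L^2}\int_O\bar\omega f^2 .
\]
Here $C$ is universal. On $O$ we have $|\bar\omega-\omega|\le C\rho_k$ and $|\nabla\bar\omega|\le C$. By \eqref{growth}, the right side is at least
\[
2\int\omega f(f+W\cdot\nabla v)-\frac54\int_O\omega f^2-C\rho_k,\qquad\text{and}\qquad\int_O\omega f^2\le\frac65\Xi_{k+1}^2+C\rho_k .
\]
The term with $\xi$ in $\cR$ changes by $2h\int\omega\xi f$. Since $2\int\omega f\gamma_{k+1}=2\Xi_{k+1}^2+\Pi_{k+1}$, the lemma follows.
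\end{proof}

\begin{proposition}[Iteration]\label{iteration}
If $\eta$ and $h$ are small, then
\begin{equation}\label{global}
\max_{k\le n}\,(\cN_k+\rho_k^2)+\sum_{k\le n}h\,\Xi_k^2+\sum_{k<n}h(\rho_k+\cJ_k)\le C\eps .
\end{equation}
Moreover, for $l<n$,
\begin{equation}\label{window}
\cR_n+C_1\rho_n^2\le\cR_l+C\eps(t_n-t_l)+h\,\Xi_l^2+C\sqrt\eps\,\rho_l .
\end{equation}
If $l=0$, the last term can be replaced by $C\eps^{3/2}$.
\end{proposition}
\begin{proof}
Let $\mathcal S_l$ be the sum of $r_S(r_S+\tau_S)$ over the stages that meet $[l,n)$. It dominates $h$, $\rho_n^2$ and $\sum_{k=l}^{n-1}h\rho_k$. We sum Lemmas \ref{static} and \ref{jump}. The terms $\Pi_k$ telescope, and \eqref{fbound} and \eqref{theta} give
\begin{equation}\label{summed}
\cR_n+\frac14\sum_{k=l+1}^nh\,\Xi_k^2+c\sum_{k=l}^{n-1}h\cJ_k\le\cR_l+h\,\Xi_l^2+C\sum_{k=l}^{n-1}h\cN_k+C\mathcal S_l .
\end{equation}

We next estimate $e_n$. The map $t\mapsto\pa_tu(t)\in L^2$ is $\frac12$-H\"older, as one checks on $\pa_sU$. Hence
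\[
\|e_k\|^2-\|e_{k-1}\|^2\le2h\int e_k(\gamma_k-W\cdot\nabla e_k)+Ch\eps\|e_k\| .
\]
The function $e_k$ is bounded, and $W$ is tangent to its jump set outside a set of length $C\rho_{k-1}$. So $|\int W\cdot\nabla(e_k^2)|\le C(\|e_k\|^2+\rho_{k-1})$. By \eqref{basic}, for every $\kappa'>0$,
\[
\|e_n\|^2\le\kappa'\sum_{k\le n}h\,\Xi_k^2+C_{\kappa'}\Big(\sum_{k\le n}h\cN_k+\mathcal S_0\Big).
\]
We combine this with \eqref{coer0} and with \eqref{summed} for $l=0$, where $\cR_0=\Xi_0=0$. For a fixed small $\kappa'$ we obtain
\[
\cN_n+\sum_{k\le n}h\,\Xi_k^2+\sum_{k<n}h\cJ_k\le C\sum_{k\le n}h\cN_k+C\mathcal S_0 .
\]
There are at most $C/\eps$ stages. So Lemma \ref{stage} gives $\mathcal S_0\le N\kappa\sum h\,\Xi_k^2+C\eps$, and for small $\kappa$ the sum is absorbed. The resulting inequality also holds for every smaller value of $n$. Gronwall's lemma yields \eqref{global}, and also $r_S+\tau_S\le C\sqrt\eps$ for every stage.

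It follows that $|m_{k,i}-p_i(t_k)|\le C\sqrt\eps$. Hence at most $C(t_n-t_l+\sqrt\eps)/\eps$ stages meet $[l,n)$. Those containing $l$ contribute at most $C\sqrt\eps\rho_l$ to $\mathcal S_l$. We apply Lemma \ref{stage} to the others, and to all of them if $l=0$. Then \eqref{summed} gives \eqref{window}.
\end{proof}

\section{Proof of the main theorem}\label{secmain}

From now on $\eta$ is fixed. The bound $\cN_n\le C\eps$ has the order required in \eqref{close}, but its constant is not small. We show that, at most times, the leading part of the error belongs to $\cD$.

\begin{lemma}\label{goodtime}
In the setting of Section \ref{seciter}, let $h\to0$, and let $1\le l<n$ satisfy $\Xi_l^2+\rho_l+\cJ_l\le M\eps$ for a fixed $M\ge1$. Then $\int|\phi_l'|^2=o(\eps)$. Along a subsequence, $(z_l,a_l)/\sqrt\eps$ converges strongly in $V\times\R^N$ to some $(z_*,a_*)$ with
\[
\|z_*\|_V+|a_*|\le C,\qquad\|z_*\|_{\cD}\le C\sqrt M,\qquad\kk_i(z_*)=0 .
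\]
\end{lemma}
\begin{proof}
\emph{Step 1: the scale $\eps$.} Rescale $u_l$ around one of its tips and subtract a constant. The rescaled Laplacian has squared $L^2$ norm $\eps\|f_l\|^2\to0$. The cracks are $\delta$-Lipschitz graphs, so by Meyers' estimate the gradients are locally bounded in some $L^{p}$ with $p>2$. Along a subsequence they converge in $L^2_{\rm loc}$ to $\nabla v$, where $\Delta v=0$ off a Lipschitz graph that is horizontal far from the origin.

By Lemma \ref{griffith} with $\rho=R\eps$ for any $R\ge M$, and by \eqref{bonnet}, $v$ satisfies $d\equiv1$. By \eqref{fourier}, all the coefficients $\alpha_m,\beta_m$ except $\alpha_1$ vanish. Hence $r\pa_rv=\frac12(v-v_0)$ and $|\pa_\vartheta v|=\sqrt{r/2\pi}\,\sin(\vartheta/2)$. The first relation makes $\pa_\vartheta v$ homogeneous of degree $1/2$. The second then shows that the direction of the slit does not depend on $r$. So $v=\pm U$ up to a constant. The sign is $+$, because $\cN_l\le C\eps$ gives $\nabla(v-U)\in L^2$.

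The rescaled $u_{l-1}$ has the same limit. By Proposition \ref{models}(c), for every $R$,
\begin{equation}\label{noconc}
\int|\phi_l'|^2+\|\nabla u_l-\nabla\hat u_l\|^2+\int_{B_{R\eps}(\text{tips})}|\nabla z_l|^2=o(\eps).
\end{equation}

\emph{Step 2: larger scales.} Let $(z_*,a_*)$ be a weak limit, and let $q=q_l$ converge to $q_*$. By the definition of $\gamma_l$, the function $F=f_l\circ\Phi_q-A_qw(t_l)$ satisfies $\|F\|^2\le C(\Xi_l^2+\cN_l+\rho_l)\le CM\eps$. The equation $A_qz_l=F$ holds weakly for test functions in $V$ that are constant on the discs of radius $M\eps$ at the tips. Any $\zeta\in V$ can be made constant there, with a change in $V$ of at most $C\|\nabla\zeta\|_{L^2(B_{2M\eps}(\text{tips}))}$. Therefore $z_*\in\cD$, and $A_{q_*}z_*$ is the weak limit of $F/\sqrt\eps$. Testing with the modification of $z_l/\sqrt\eps-z_*$ and using \eqref{noconc}, we get strong convergence.

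Finally let $v_*=(w(t_l)+\sqrt\eps z_*)\circ\Phi_{-q}$. Then $\|\nabla u_l-\nabla v_*\|=o(\sqrt\eps)$, and $(f_l-\Delta v_*)/\sqrt\eps\to0$ weakly. By \eqref{rellich},
\[
G_{l,i}=-\cT(v_*;X_i)+o(\sqrt\eps)=\big(1+\sqrt\eps\,\kk_i(z_*)\big)^2+o(\sqrt\eps).
\]
Since $\cJ_l\le M\eps$, we conclude that $\kk_i(z_*)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that, for small $h$, all indices with $t_k\le T$ are close. Indeed, the estimates then follow from \eqref{global}, \eqref{basic} and \eqref{growth}, since $\sqrt\eps=h^{1/4}$.

Suppose instead that, along a sequence $h\to0$, there is a first index $n$ with $t_n\le T$ which is not close. Then Section \ref{seciter} applies. We may assume that $t_n\to t_*$. Fix a small $\sigma>0$. The constants $C$ below do not depend on $\sigma$.

\emph{Step 1: choice of an earlier time.} Suppose that $t_*>0$. Consider $C/\sigma$ dyadic windows $t_n-t\in[\tau,2\tau)$ with $\tau<\min\{\sigma,t_*/4\}$. By \eqref{global}, along a subsequence one fixed window contains an index $l$ with
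\[
\Xi_l^2+\rho_l+\cJ_l\le M\eps,\qquad M=\sigma/\tau .
\]
Let $(z^\flat,a^\flat)=\sqrt\eps\,(z_*,a_*)$ be given by Lemma \ref{goodtime}. If $t_*=0$, we take $l=0$, $\tau=\sigma$, $M=1$ and $(z^\flat,a^\flat)=0$. In both cases \eqref{coer2} gives $\cR_l=\cG(t_l,z^\flat,a^\flat)+o(\eps)$. By \eqref{quad} and \eqref{window},
\begin{equation}\label{final1}
\cR_n+C_1\rho_n^2\le\cG(t_n,z^\flat,a^\flat)+C\tau\eps+o(\eps).
\end{equation}

\emph{Step 2: continuity in $L^2$.} Put $z'=z_n-z^\flat$, $a'=a_n-a^\flat$ and $z^\circ=z'-a'\cdot Dw(t_n)$. We claim that
\begin{equation}\label{final2}
\|z^\circ\|\le C\sqrt{\tau\eps}+o(\sqrt\eps).
\end{equation}
The functions $z^\circ/\sqrt\eps$ are precompact in $L^2$. So it is enough to test with a fixed $\zeta\in C_c^\infty(\T\setminus\Gamma)$ with $\|\zeta\|\le1$. Let $F_k=\int\zeta\,(e_k\circ\Phi_{p(t_k)})$. By \eqref{global},
\[
F_k=\int\zeta\,\big(z_k-a_k\cdot Dw(t_k)\big)+O_\zeta(\eps).
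\]
By Taylor expansion in time and \eqref{xi},
\[
F_k-F_{k-1}=h\int\zeta\,\big(\gamma_k+(Z-W)\cdot\nabla e_k\big)\circ\Phi_{p(t_k)}+O_\zeta\big(h^2(1+\Xi_k)\big).
\]
By \eqref{basic} and \eqref{global}, $|F_n-F_l|\le C\sqrt{\tau\eps}+o(\sqrt\eps)$. Since $\|Dw(t_n)-Dw(t_l)\|\le C\tau$, this proves \eqref{final2}.

\emph{Step 3: conclusion.} We have $\kk_i(w+z^\flat)=1$. So in \eqref{dG} and \eqref{dG2} the terms at the tips cancel, by \eqref{rellich}. For $v=(w+z^\flat)\circ\Phi_{-p-a^\flat}$ at time $t_n$ we also have
\[
\|\Delta v+W\cdot\nabla v-\xi\|\le C(\|z^\flat\|_{\cD}+|a^\flat|)\le C\sqrt{M\eps}.
\]
Therefore
\[
\big|d\cG(t_n,z^\flat,a^\flat)[z',a']\big|\le C\sqrt{M\eps}\,(\|z^\circ\|+\eps)\le C\sqrt\sigma\,\eps+o(\eps).
\]
We insert this, \eqref{final1} and \eqref{final2} in \eqref{coer}. The integral over $O$ is $o(\eps)$, because $\rho_n\to0$. We obtain
\[
\|z'\|_V^2+\int|\phi_n'|^2\le C\sqrt\sigma\,\eps+o(\eps),\qquad\|z^\flat\|_{\cD}+|a_n|\le C\sqrt{M\eps}.
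\]
Choose $\sigma$ with $C\sqrt\sigma<\eta$. Then $n$ is close for small $h$, a contradiction.
\end{proof}

\section{Existence of healing solutions}\label{secex}

We add a viscous term to Griffith's criterion, as is done for quasistatic cracks in \cite{KMZ}, and prove an estimate independent of the viscosity. We write $\kk=(\kk_1,\dots,\kk_N)$, $c=(c_1,\dots,c_N)$ and $\mathbf 1=(1,\dots,1)$.

\begin{proof}[Proof of Theorem \ref{exist}]
The class is nonempty: join the cracktips at the two ends of each arc by a function with positive jump and zero normal derivative, and use such a function along each closed curve. We orient the coordinates so that a given element has $\kk=\mathbf 1$. Near a tip the jump of $U_i$ dominates that of $w_{\rm reg}$. So the condition on the jump is open in $\{w\in\cD:\kk(w)=\mathbf 1\}$, and it suffices to solve \eqref{fixed} with $\dot p(0)=c$ for a dense set of data in this affine space.

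\emph{Step 1: compatible data.} Let $\mathcal A_0=A_0+c\cdot D$ and $\mathcal A_1=\frac d{dt}A_{ct}|_{t=0}$. Call $w_0\in\cD$ compatible if
\[
w_1:=\mathcal A_0w_0\in\cD,\qquad w_2:=\mathcal A_0w_1+\mathcal A_1w_0\in\cD,\qquad\kk(w_0)=\mathbf 1,\quad\kk(w_1)=\kk(w_2)=0 .
\]
For large $\lambda$, both $P=\lambda-\mathcal A_0$ and $\tilde P=P+\mathcal A_1P^{-1}$ are isomorphisms from $\cD$ to $L^2$. In terms of $F_1=Pw_0$ and $F_2=\tilde PF_1=\lambda^2w_0-2\lambda w_1+w_2$, compatibility means that $\kk(w_0)=\mathbf 1$, $F_j\in\cD$ and $\kk(F_j)=\lambda^j\mathbf 1$.

Each affine space $\{F\in\cD:\kk(F)=\lambda^j\mathbf 1\}$ is dense in $L^2$. A dense affine subspace meets a closed affine subspace of finite codimension in a dense subset of the latter. We apply this first to $F_1$ and then to $F_2$, and find that the compatible data are dense.

\emph{Step 2: the viscous problem.} For compatible $w_0$ and $\nu\in(0,1)$ consider
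\begin{equation}\label{viscous}
\dot w=A_pw+\dot p\cdot Dw,\qquad\nu(\dot p-c)=\kk(w)-\mathbf 1,\qquad(w,p)(0)=(w_0,0).
\end{equation}
After solving for $\dot p$, the right side is a smooth map from an open subset of $\cD\times\R^N$ to $L^2\times\R^N$. Its differential is a compact perturbation of $A_p$, hence sectorial. The system obtained by adjoining the first two time derivatives has a triangular differential with the same diagonal, and its initial value lies in the domain.

By the local theory in \cite[Chapter 8]{Lu}, there is a solution of class $C^2$ with values in $\cD\times\R^N$. It is smooth in time for $t>0$, and it can be continued as long as it is uniformly continuous in this space and $p$ is small. By compatibility, $\dot p(0)=c$, $\ddot p(0)=\pa_t^3p(0)=0$, $\dot w(0)=w_1$ and $\ddot w(0)=w_2$.

\emph{Step 3: a uniform estimate.} Suppose that on some interval $p$ is small, $\kk_i(w)\ge1/2$, and
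\begin{equation}\label{boot}
\|w\|_{\cD}+\|\dot w\|_{\cD}+\|\ddot w\|_{\cD}+|\dot p|+|\ddot p|\le M .
\end{equation}
The constants below depend on $M$ but not on $\nu$. Put $z=\pa_t^3w$, $a=\pa_t^3p$ and $z^\circ=z-a\cdot Dw$. Differentiating \eqref{viscous} twice gives
\begin{equation}\label{zcirc}
z^\circ=\pa_t^2(A_pw)+\dot p\cdot D\ddot w+2\ddot p\cdot D\dot w .
\end{equation}
One more derivative gives $\|\pa_tz^\circ-A_pz\|\le C(1+|a|+\|z\|_V)$ and $\kk(z)=\nu\dot a$.

Let $\langle\cdot,\cdot\rangle_p$ be the $L^2$ product with weight $\det\nabla\Phi_p$. Polarizing \eqref{rellich}, we find
\[
\langle A_pz,D_iw\rangle_p=\kk_i(w)\kk_i(z)-\langle A_pw,D_iz\rangle_p+O(\|z\|_V)=\nu\,\kk_i(w)\dot a_i+O(\|z\|_V).
\]
Consequently,
\[
\frac d{dt}\Big(\langle z^\circ,z^\circ\rangle_p+\nu\sum_i\kk_i(w)a_i^2\Big)+\frac1C\|\nabla z\|^2\le C\big(1+|a|^2+\|z^\circ\|^2+(|a|+\|z^\circ\|)\|z\|_V\big).
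\]
We use Lemma \ref{interp} and $\|z\|\le\|z^\circ\|+C|a|$ to absorb the terms with $a$ and $z$. This gives
\[
\frac d{dt}\Big(\langle z^\circ,z^\circ\rangle_p+\nu\sum_i\kk_i(w)a_i^2\Big)+\frac1C\big(\|z\|_V^2+|a|^2\big)\le C(1+\|z^\circ\|^2).
\]
The initial value of the first bracket does not depend on $\nu$. So, for a time $T(M)>0$, we have $\|z^\circ\|\le\|z^\circ(0)\|+1$, and $(z,a)$ is bounded in $L^2(0,T;V\times\R^N)$.

After decreasing $T(M)$, the quantities $p,\dot p,\ddot p$, the functions $w,\dot w$ in $\cD$, and $\ddot w$ in $V$ stay as close as we wish to their initial values. Then \eqref{zcirc} bounds $\|\ddot w\|_{\cD}$ by a constant that depends only on the data. If $M$ was chosen large, \eqref{boot} therefore persists on $[0,T(M)]$ for all $\nu$.

Letting $\nu\to0$, we obtain a solution of \eqref{fixed} with $w\in W^{2,\infty}(0,T;\cD)\cap H^3(0,T;V)$ and $p\in H^3(0,T)$. The nonlinear terms pass to the limit because $p$ converges in $C^2$. This solution has the regularity required in Definition \ref{defheal}, and $\dot p_i<0$ for a short time.
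\end{proof}

\end{document}
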